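\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{CorollaryX}[TheoremX]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\mathit{id}}

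\begin{document}

\title{Reeb Pseudo-Rotations and Spherical Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which spherical space forms, with their standard contact
structure, carry a Reeb flow with finitely many prime closed orbits. In
every dimension, these are exactly the lens spaces. On all other space
forms, every Reeb flow has infinitely many non-contractible prime closed
orbits. No non-degeneracy or index condition is imposed. We derive this
from a fixed point theorem: if a star-shaped hypersurface has finitely
many closed characteristics, then every quasi-elementary group of its
linear symplectic or anti-symplectic symmetries preserves one of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

A Reeb flow with finitely many prime closed orbits is called a
\emph{Reeb pseudo-rotation}. It is a basic open problem to decide which
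closed contact manifolds carry such a flow. In this paper we solve the
problem for spherical space forms of all dimensions.

In dimension three the problem is well understood. When the first Chern
class of the contact structure is torsion, a pseudo-rotation has exactly
two prime orbits and the manifold is a lens space, possibly $S^3$. This
is a theorem of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu,
\cite{CGHHL1,CGHHL2}; see \cite{CGHP,CDR} for earlier results on
non-degenerate flows. The proofs rest on embedded contact homology and
surfaces of section, which are specific to that dimension.

In higher dimensions not even a conjectural list is available; cf.\
\cite[Sect.\ 1.1]{CGG1}. To the best of our knowledge, the known
obstructions to pseudo-rotations are of two kinds. Either symplectic or
contact homology has unbounded rank, \cite{McL,HM}, or one uses a free
homotopy class of infinite order, as in the contact Conley conjecture
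for prequantization bundles, \cite{GGM,GS}. A space form
$S^{2n-1}/\Gamma$ meets neither condition. Its fundamental group is
finite, and it carries a periodic Reeb flow of positive index. For
cyclic $\Gamma$, pseudo-rotations come from irrational ellipsoids. We
show that for all other $\Gamma$ there are none.

Our starting point is the argument by which \c{C}ineli, Ginzburg and
G\"urel exclude closed orbits of negative mean index for non-degenerate
pseudo-rotations, \cite[Thm.\ B]{CGG2}. For a pseudo-rotation, the
dimension of the filtered homology is a bounded function of the action.
By the Smith inequality, it cannot drop when the action is multiplied by
the characteristic $p$ of the ground field. Hence it equals its maximum
on arbitrarily long intervals, and there the bars line up in chains of
increasing degree. This idea builds on \cite{CGG1} and on the work of
Seidel, Shelukhin and Zhao, \cite{Se,ShZ,Sh}.

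We add two steps to it. First, we replace the chains by the statement
that on these intervals the $S^1$-equivariant cohomology is a free
$\F_p[u]$-module. This statement needs no non-degeneracy and, unlike a
choice of chains, it respects symmetries. Secondly, we take characters.
The outcome is an integrality constraint on the stabilizers of closed
orbits, which a non-cyclic group acting freely cannot satisfy.

The results are stated in Section \ref{sec:results}. Section
\ref{sec:prelim} sets up a finite-dimensional model of the filtered
homology and establishes the properties of it that we need. In Section
\ref{sec:AB} we reduce all results to Theorem \ref{thm:char}, which is
then proved in Section \ref{sec:char}.

\subsection{Main results and a discussion}
\label{sec:results}

\subsubsection{Space forms}

Let $\Gamma\subset\mathrm U(n)$, $n\geq2$, be a finite group acting
freely on $S^{2n-1}$. The standard contact structure descends to
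$Y=S^{2n-1}/\Gamma$. By a Reeb flow on $Y$ we mean the flow of an
arbitrary smooth contact form defining this structure. Free homotopy
classes of loops in $Y$ correspond to conjugacy classes in $\Gamma$.

\begin{TheoremX}
\label{thm:space}
The space form $Y=S^{2n-1}/\Gamma$ carries a Reeb pseudo-rotation if and
only if $\Gamma$ is cyclic. Moreover, for every Reeb flow on $Y$:
\begin{itemize}
\item[\rm(i)] if $\gamma\in\Gamma$ has non-cyclic centralizer, then
infinitely many prime closed orbits have an iterate in the free homotopy
class of $\gamma$;
\item[\rm(ii)] if $\Gamma$ is not cyclic, then there are infinitely many
non-contractible prime closed orbits.
\end{itemize}
\end{TheoremX}

The theorem applies, for instance, to the quotient of $S^{4k-1}$ by the
quaternion group or the binary icosahedral group. For $n=2$, its first
assertion follows from \cite{CGHHL1,CGHHL2}. For $n\geq3$, the closest
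earlier results concern dynamically convex flows on the sphere,
\cite{CGG1,CGG3}. By \cite[Cor.\ D]{CGG1}, the homologically visible
orbits of a dynamically convex pseudo-rotation have distinct periods, so
each of them is preserved by every symplectic symmetry. This yields the
first assertion within the class of flows with dynamically convex lift.
The point of Theorem \ref{thm:space} is that nothing is assumed about
the flow.

\subsubsection{Symmetric hypersurfaces}

Let $\Sigma\subset\R^{2n}$ be a smooth star-shaped hypersurface. A
\emph{closed characteristic} is the image of a closed Reeb orbit on
$\Sigma$. A \emph{symmetry} is a linear map $g$ such that
$g(\Sigma)=\Sigma$ and $g^*\omega=\eps(g)\,\omega$ with $\eps(g)=\pm1$.
Symmetries permute the closed characteristics.

Fix a symplectic symmetry $\gamma$ of finite order. (The main case is
$\gamma=\id$.) We call a group $G$ of symmetries \emph{compatible} with
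$\gamma$ if $g\gamma g^{-1}=\gamma^{\eps(g)}$ for all $g\in G$. Such a
group permutes the $\gamma$-invariant closed characteristics.

Recall that a finite group is \emph{quasi-elementary} if it is a
semi-direct product $\langle c\rangle\rtimes P$, where $P$ is an
$\ell$-group for a prime $\ell$ and the order of $c$ is prime to $\ell$.
Cyclic groups, dihedral groups and groups of prime power order are
quasi-elementary.

\begin{TheoremX}
\label{thm:fixed}
Assume that $\Sigma$ has only finitely many $\gamma$-invariant closed
characteristics. Then every quasi-elementary group of symmetries
compatible with $\gamma$ preserves one of them.
\end{TheoremX}

Here the group need not act freely. Symmetry alone can therefore force
infinitely many orbits.

\begin{CorollaryX}
\label{cor:sym}
A star-shaped hypersurface has infinitely many closed characteristics if
it is invariant under one of the following:
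\begin{itemize}
\item[\rm(i)] an anti-symplectic linear map $g$ such that $g^2$ has no
non-zero fixed vector;
\item[\rm(ii)] a quasi-elementary subgroup of $\mathrm U(n)$ with no
invariant complex line.
\end{itemize}
\end{CorollaryX}

\begin{Example}[Potential wells]
Let $U\colon\R^n\to\R$ be smooth and proper, with
$\langle\nabla U(q),q\rangle>0$ for $q\neq0$. Assume that $U$ is
invariant under an orthogonal map $R$ without real eigenvalues. The
levels of $|p|^2/2+U(q)$ above $U(0)$ are star-shaped, and Part (i)
applies to $g(q,p)=(Rq,-Rp)$. Thus each of these levels carries
infinitely many periodic orbits, whether or not $U$ is convex. For
instance, one can take a periodic Fermi--Pasta--Ulam chain with an odd
number of particles, fixed center of mass and a restoring interaction
force, and let $R$ be the cyclic shift.
\end{Example}

\begin{Remark}
The unit cotangent bundle of a reversible Finsler metric on $S^2$ is
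doubly covered by a star-shaped hypersurface in $\R^4$, and the reversal
lifts to an anti-symplectic linear map with square $-\id$. Hence Part
(i) contains the theorem of Bangert and Franks, \cite{Ba,Fr}. That
theorem has recently been extended to Riemannian spheres and projective
spaces of all dimensions, \cite{OAI,CDZ}. We do not use these results.
\end{Remark}

\subsubsection{Induced characters}

Both theorems are consequences of the following constraint.

\begin{TheoremX}
\label{thm:char}
Assume that $\Sigma$ has only finitely many $\gamma$-invariant closed
characteristics $x_1,\dotsc,x_r$. Let $G$ be a finite group of
symmetries compatible with $\gamma$, and set
$G_j=\{g\in G\mid g(x_j)=x_j\}$. Then the trivial character of $G$ is an
integer combination of characters $\Ind_{G_j}^G\chi$, where $\chi$
ranges over the characters of representations of $G_j$ over $\Q$.
\end{TheoremX}

\begin{Remark}
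We do not know whether Theorem \ref{thm:fixed} holds for all finite
groups. Theorem \ref{thm:char} alone cannot decide this. By the
Witt--Berman induction theorem, \cite[Chap.\ 12]{Serre}, its conclusion
holds as soon as every quasi-elementary subgroup lies in some $G_j$.
\end{Remark}

\section{Preliminaries}
\label{sec:prelim}

Throughout this section we are in the setting of Theorem \ref{thm:char}.
Instead of symplectic homology we use a finite-dimensional reduction of
the action functional, in which all group actions are linear and Smith
theory is classical. Morse theory of this kind for star-shaped
hypersurfaces goes back to Viterbo, \cite{Vi}.

\subsection{Conventions and notation}

Identify $\R^{2n}$ with $\C^n$, so that
$\omega(v,w)=\langle iv,w\rangle$ for the real inner product. The group
generated by $G$ and $\gamma$ is finite. After a linear symplectic
change of coordinates, we may thus assume that its elements are unitary
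or anti-unitary.

Let $H$ be the positively homogeneous function of degree two equal to
$1$ on $\Sigma$. The flow $\varphi^t$ of $\dot z=i\nabla H(z)$ restricts
to the Reeb flow on $\Sigma$. Fix $\kappa>0$ and $K$ such that
$H(z)\geq\kappa|z|^2$ and $\nabla H$ is $K$-Lipschitz. Then
$2\kappa\leq K$.

Denote by $m$ the order of $\gamma$ and by $a_j$ the minimal period of
$x_j$. The \emph{spectrum} is the set
\[
\CS=\{t>0\mid \varphi^{t/m}(z)=\gamma z\text{ for some }z\in\Sigma\}.
\]
The orbit of such a point $z$ is $\gamma$-invariant and $t$-periodic, so
$\CS\subset\bigcup_j a_j\Z$. In particular, $\CS$ is discrete. Note that
$p\,\CS\subset\CS$ when $p\equiv1\pmod m$.

Let $\CI$ be the group of virtual characters of $G$ generated by the
induced characters from Theorem \ref{thm:char}. It is closed under
multiplication by characters of rational representations of $G$, e.g.,
by $\eps$. We write $[M]$ for the character of a finite-dimensional
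$\Q[G]$-module $M$. We use the same notation for the Brauer character of
an $\F_p[G]$-module when $p\nmid|G|$; see \cite[Part III]{Serre}.
Characters are additive in exact sequences, and a $G$-lattice over
$\Z_{(p)}$ has the same character over $\Q$ and over $\F_p$.

\subsection{The filtered homology}

\subsubsection{Reduction to finite dimensions}

Let $\CL$ be the space of loops $z\in H^{1/2}(\R/\Z;\C^n)$ such that
$z(s+1/m)=\gamma z(s)$. A \emph{weight} is a positive continuous
$(1/m)$-periodic function $\mu$. For $z=\sum z_ke^{2\pi iks}\in\CL$, set
\[
\CA_\mu(z)=\sum_k\pi k|z_k|^2-\int_0^1\mu(s)H(z(s))\,ds .
\]
The critical points of $\CA_\mu$ are the solutions of
$\dot z=\mu\, i\nabla H(z)$ in $\CL$. Non-zero solutions exist if and
only if $\int_0^1\mu\in\CS$.

For a real $\nu>0$, let $\CL_\nu\subset\CL$ be the span of the Fourier
modes with $|k|\leq\nu$. Denote by $B_\nu$ and $S_\nu$ its unit ball and
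unit sphere in the $L^2$-norm. Assume that
\begin{equation}
\label{eq:large}
K\max\mu\leq\pi\nu .
\end{equation}
Let $w_+$ and $w_-$ range over the modes with $k>\nu$ and $k<-\nu$,
respectively. For $v\in\CL_\nu$, the function $\CA_\mu(v+w_++w_-)$ is
uniformly convex in $w_+$ and uniformly concave in $w_-$. We can
therefore apply the saddle point reduction of Amann and Zehnder,
\cite{AZ}, and set
\[
F_\mu(v)=\min_{w_+}\max_{w_-}\CA_\mu(v+w_++w_-).
\]
The saddle point $z(v)=v+w$ is unique, and $w$ is the fixed point of the
$L^2$-contraction
\begin{equation}
\label{eq:contr}
w\mapsto(-i\,d/ds)^{-1}\Pi\big(\mu\nabla H(v+w)\big),
\end{equation}
where $\Pi$ is the projection to the modes with $|k|>\nu$. For a
constant weight $\mu\equiv t$ we write $\CA_t$ and $F_t$. The reduction
has the following properties.

\begin{itemize}
\item[(F1)] The function $F_\mu$ is positively homogeneous of degree two
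and of class $C^1$, jointly in $v$ and in the parameter of an affine
family of weights. It decreases as $\mu$ increases, and
$\partial_tF_t(v)=-\int H(z(v))<0$ for $v\neq0$. The map $v\mapsto z(v)$
is a bijection between the critical points of $F_\mu$ and those of
$\CA_\mu$.

\item[(F2)] The circle $S^1=\R/\Z$ acts on $\CL_\nu$ by time shifts, and
$G$ acts by $(gz)(s)=g\,z(\eps(g)s)$. These combine into an orthogonal
action of $S^1\rtimes G$, which preserves $F_t$.

\item[(F3)] The points of $\CL_\nu$ fixed by $\Z_d\subset S^1$ are the
loops $s\mapsto v(ds)$, where $v$ has modes $|k|\leq\nu/d$ and
$v(s+d/m)=\gamma v(s)$. On such loops,
$F_t(v(d\,\cdot))=d\,F_{t/d}(v)$, with the reduction on the right taken
at $\nu/d$.

\item[(F4)] Near a non-zero critical point, $F_t(v)$ is $C^\infty$ in
$(t,v)$. Every vector in the kernel of its Hessian is the projection of
a $1$-periodic solution of the linearized equation.
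\end{itemize}

Property (F1) is the standard outcome of the reduction. Properties (F2)
and (F3) follow from the uniqueness of the saddle point. For (F4), note
that a non-zero solution never passes through the origin, so the map
\eqref{eq:contr} is smooth near it in the $H^1$-topology. Its derivative
in $w$ is compact and has no non-zero fixed vector. Hence the implicit
function theorem shows that $z(v)$ is smooth. Differentiating the
equations for $z(v)$ and $\nabla F_t(v)$ gives the claim about the
kernel.

\subsubsection{Sublevel sets}

Set
\[
X_{\mu,\nu}=\{v\in S_\nu\mid F_\mu(v)\leq0\}.
\]
We drop $\nu$ from the notation when it is fixed. These sets grow with
$\mu$. The cohomology of the pair $(B_\nu,X_{t,\nu})$ is the shifted
reduced cohomology of $X_{t,\nu}$, and it plays the role of filtered
symplectic homology.

If $\int\mu\notin\CS$, then $0$ is a regular value of $F_\mu|_{S_\nu}$
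by Euler's identity. Hence $X_\mu$ is a compact manifold with boundary.
It changes by an ambient isotopy along an affine family of weights whose
integrals avoid $\CS$.

\begin{Lemma}
\label{lem:small}
For all sufficiently small $t>0$, the total cohomology
$\HH^*(B_\nu,X_t;\Z)$ is isomorphic to $\Z$. If $\nu\geq m$, then $X_t$
is non-empty.
\end{Lemma}

\begin{proof}
Deform $H$ linearly to $\kappa|z|^2$. The gradients remain
$K$-Lipschitz, so the reduction applies throughout. By Wirtinger's
inequality, no non-zero critical points appear when $tK<2\pi$. Thus
$X_t$ changes by an isotopy. At the end,
$F_t(v)=\sum(\pi k-t\kappa)|v_k|^2$, and $X_t$ retracts onto the unit
sphere in the span of the modes with $k\leq0$. This span is non-zero
when $\nu\geq m$.
\end{proof}

\subsection{The length of bars}

For symplectic homology, a uniform bound on the length of bars is proved
in \cite{GS}, following an idea of Irie. We give a direct proof in our
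model.

\begin{Proposition}
\label{prop:bars}
There exist constants $C>0$ and $\Lambda>K/\pi$ with the following
property. If $t\geq1$ and $t'\geq t+C$ are outside $\CS$ and
$\nu\geq\Lambda t'$, then the inclusion $X_{t,\nu}\to X_{t',\nu}$ is
null-homotopic. As a consequence, the map
$\HH^*(B_\nu,X_{t'})\to\HH^*(B_\nu,X_t)$ is zero for any coefficients.
\end{Proposition}

\begin{proof}
Set
\[
c=4\pi m+1,\qquad C=\frac{c^2}{2\kappa},\qquad
\Lambda=2m(K+1)+K\big(1+C(K+1)\big).
\]
We will contract $X_t$ to a loop $e$ concentrated on short time
intervals. Let $M=\lceil Kt\rceil\leq(K+1)t$, and let
$\Phi_M(s)=\sum_{|l|<M}(1-|l|/M)e^{2\pi ils}\geq0$ be the Fej\'er
kernel. Pick a unit vector $\xi$ with $\gamma\xi=e^{2\pi iq/m}\xi$,
where $0\leq q<m$. Set
\[
e(s)=M^{-1}e^{2\pi i(q+mM)s}\,\Phi_M(ms)\,\xi .
\]
The modes of $e$ lie in $(0,2mM)$, so $e\in\CL_\nu$. We have
\[
\|e\|_{L^1}=1/M,\qquad\|e\|_{L^\infty}=1,\qquad
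\|e\|_{L^2}^2\geq2/(3M).
\]
The coefficients of $e$ are symmetric about the mode $q+mM$. Therefore,
\begin{equation}
\label{eq:e}
\sum_k\pi k|e_k|^2-\frac{tK}{2}\|e\|^2_{L^2}
\geq\Big(\pi-\frac12\Big)M\|e\|^2_{L^2}\geq\frac32 .
\end{equation}
Let $\rho=|\dot e|+tK|e|$. By Bernstein's inequality in $L^1$ and in
$L^\infty$, we have $\int\rho\leq c$ and $\max\rho\leq cM$. Hence the
$(1/m)$-periodic function $\beta=c\rho/(2\kappa)$ satisfies
$\int\beta\leq C$ and $\max\beta\leq CM$.

Let $y\in\CL$ and $\sigma\geq0$. Since $\nabla H$ is $K$-Lipschitz and
vanishes at the origin,
\[
H(y-\sigma e)\leq H(y)+\sigma K|y||e|+\sigma^2K|e|^2/2 .
\]
Together with \eqref{eq:e} and the Cauchy--Schwarz inequality, this
gives
\begin{align*}
\CA_t(y-\sigma e)
&\geq\CA_t(y)-\sigma\int\rho|y|+\frac32\sigma^2\\
&\geq\CA_t(y)-\frac12\Big(\int\rho|y|\Big)^2+\sigma^2\\
&\geq\CA_t(y)-\frac c2\int\rho|y|^2+\sigma^2
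\ \geq\ \CA_{t+\beta}(y)+\sigma^2 .
\end{align*}

Add a non-negative constant to $t+\beta$ to obtain a weight $\mu_0$ with
$\int\mu_0=t'$, and set $\mu_\theta=(1-\theta)\mu_0+\theta t'$ for
$\theta\in[0,1]$. Then $t\leq\mu_\theta\leq t'+CM$, so \eqref{eq:large}
holds for all $\mu_\theta$. Since $e\in\CL_\nu$, we can take the min-max
over $w_\pm$ on both sides of the last estimate. This yields
\[
F_{\mu_0}(v+\sigma e)\leq F_t(v)-\sigma^2
\quad\text{for all }v\in\CL_\nu .
\]
In particular, for $v\in X_t$ the vector $v+\sigma e$ is non-zero and
its normalization lies in $X_{\mu_0}$. Letting $\sigma$ run from $0$ to
$\infty$, we contract $X_t$ in $X_{\mu_0}$ to the point $e/\|e\|_{L^2}$.

Finally, all weights $\mu_\theta$ have the same integral $t'\notin\CS$.
Thus the sets $X_{\mu_\theta}$ move by an ambient isotopy, and each of
them contains $X_t$. Hence $X_t$ is also contractible in
$X_{\mu_1}=X_{t'}$.
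\end{proof}

Lemma \ref{lem:small} and Proposition \ref{prop:bars} show, in
particular, that $\CS\neq\emptyset$. Thus $r\geq1$, and we set
$a=\min a_j$.

\subsection{Local homology}

For $\tau\in\CS$ and $\nu\geq\Lambda\tau$, set
$X_\pm=X_{\tau\pm\delta,\nu}$, where $\delta>0$ is small. The uniform
bound in the next proposition comes from the argument of Gromoll and
Meyer, \cite{GM1,GM2}; cf.\ \cite{McL,HM} for its Floer theoretic
versions.

\begin{Proposition}
\label{prop:local}
The pairs $(X_+,X_-)$ have the following properties.
\begin{itemize}
\item[\rm(i)] The characters of $\HH^i(X_+,X_-;\Q)$ and
$\HH^i_{S^1}(X_+,X_-;\Q)$ lie in $\CI$ for all $i$.
\item[\rm(ii)] There is a constant $b$ such that
$\dim\HH^*(X_+,X_-;\F)\leq b$ for every field $\F$, whenever
$\Lambda\tau\leq\nu\leq4\Lambda\tau$.
\item[\rm(iii)] There is a constant $p_0>|G|$ with the following
property. Let $p\geq p_0$ be a prime,
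$\Lambda\tau\leq\nu\leq4\Lambda\tau$ and
$\tau\notin\bigcup_jpa_j\Z$. Then $\HH^*_{S^1}(X_+,X_-;\F_p)$ is
finite-dimensional and its character in each degree lies in $\CI$.
\end{itemize}
\end{Proposition}

\begin{proof}
Near the closure of $X_+\setminus X_-$ in $S_\nu$, define a function $f$
by $F_{f(v)}(v)=0$. By (F1) and (F2), it is of class $C^1$ and invariant
under $S^1\rtimes G$, and its sublevel sets are cut out by the sets
$X_t$. Its critical points are the critical points of $F_\tau$ on
$S_\nu$. They form a disjoint union of $S^1$-orbits $O_j$, one for each
$x_j$ on which $\varphi^{\tau/m}=\gamma$. The isotropy group of $O_j$ is
$\Z_k$, where $\tau=ka_j$.

By the deformation lemma and excision (see, e.g., \cite{Ch}),
\begin{equation}
\label{eq:sum}
\HH^*(X_+,X_-)=\bigoplus_j
\HH^*\big(\{f<\tau\}\cup O_j,\{f<\tau\}\big),
\end{equation}
and the same holds for $S^1$-equivariant cohomology. The group $G$
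permutes the summands in the same way as it permutes the $x_j$. So both
sides are sums of modules induced from the groups $G_j$. This proves
(i).

Let $D_j\subset S_\nu$ be a small $\Z_k$-invariant disk orthogonal to
$O_j$. By (F4), the restriction $f_j=f|_{D_j}$ is smooth, and it has an
isolated critical point at the center. Denote by $C^*(f_j)$ its critical
groups, i.e., the cohomology of the pair
$(\{f_j<\tau\}\cup\{\text{center}\},\{f_j<\tau\})$. Over $\Z$ they are
finitely generated. A neighborhood of $O_j$ has the form
$S^1\times_{\Z_k}D_j$. By the Wang sequence, the $j$th summand in
\eqref{eq:sum} has dimension at most $2\dim C^*(f_j;\F)$. Its
equivariant counterpart equals $C^*(f_j)^{\Z_k}$ whenever $k$ is
invertible in the coefficient ring.

We claim that for $\Lambda\tau\leq\nu\leq4\Lambda\tau$ only finitely
many groups $C^*(f_j;\Z)$ occur, up to isomorphism and a shift of
degrees. Let $P_j$ be the linearization of $\varphi^{a_j}$ at a point of
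$x_j$. Let $m_j$ be the least common multiple of the orders of the roots
of unity among its eigenvalues. Set $k'=\gcd(k,m_j)$ and $d=k/k'$. Then
\[
\ker\big(P_j^k-\id\big)=\ker\big(P_j^{k'}-\id\big).
\]
Thus every $1$-periodic solution of the linearized equation has period
$1/d$.

The Hessian of $f_j$ is a positive multiple of the restriction of the
Hessian of $F_\tau$. The latter annihilates the radial direction and the
direction of $O_j$, which together are complementary to $D_j$. Hence, by
(F4), the kernel of the Hessian of $f_j$ is fixed by $\Z_d$. By the
equivariant splitting lemma of \cite{GM1}, the function $f_j$ and its
restriction to $D_j^{\Z_d}$ then have the same critical groups up to a
shift.

By (F3), the germ of this restriction is determined, up to a positive
factor, by $j$, $k'$, the residue of $d$ modulo $m$, and
$\lfloor\nu/d\rfloor$. Here $k'$ divides $m_j$ and
$\nu/d\leq4\Lambda k'a_j$. There are only finitely many such data, which
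proves the claim.

Part (ii) follows at once. For (iii), choose $p_0>|G|$ so that none of
these finitely many groups has $p$-torsion for $p\geq p_0$. By
assumption, $p$ does not divide the order $k$ of any isotropy group at
the level $\tau$. Then
\[
\HH^*_{S^1}\big(X_+,X_-;\Z_{(p)}\big)
=\bigoplus_jC^*\big(f_j;\Z_{(p)}\big)^{\Z_k}
\]
is free of finite rank. Hence the equivariant cohomology has the same
graded character over $\F_p$ as over $\Q$, and (iii) follows from (i).
\end{proof}

\subsection{The Smith inequality and the case of equality}

Fix a prime $p\equiv1\pmod m$. For $t\notin\CS$ and $\nu\geq\Lambda t$,
set
\[
V_{t,\nu}=\HH^*(B_\nu,X_{t,\nu};\F_p),\qquad
E_{t,\nu}=\HH^*_{S^1}(B_\nu,X_{t,\nu};\F_p).
\]
Then $E=E_{t,\nu}$ is a finitely generated graded module over
$\HH^*(BS^1;\F_p)=\F_p[u]$, where $\deg u=2$. The group $G$ acts on $E$
and on $V=V_{t,\nu}$, and $g(uy)=\eps(g)\,u\,g(y)$ for $y\in E$. The
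Gysin sequence
\[
\dotsb\to E^{i-2}\stackrel{u}{\longrightarrow}E^i\to V^i\to E^{i-1}
\stackrel{u}{\longrightarrow}E^{i+1}\to\dotsb
\]
shows that
\begin{equation}
\label{eq:gysin}
\dim V=\rk E+2\dim\ker u .
\end{equation}
Moreover, if $E$ is free, then the natural map $E\to V$ induces an
isomorphism $E/uE\cong V$. This isomorphism commutes with $G$ and with
restriction maps.

\begin{Proposition}
\label{prop:smith}
Let $pt\notin\CS$ and $\nu\geq\Lambda t$. Then
$\dim V_{pt,p\nu}\geq\dim V_{t,\nu}$. If equality holds, then
$E_{pt,p\nu}$ is a free $\F_p[u]$-module.
\end{Proposition}

\begin{proof}
Write $(B,X)=(B_{p\nu},X_{pt,p\nu})$ and $E=E_{pt,p\nu}$. Since
$p\equiv1\pmod m$, property (F3) identifies the fixed point set of
$\Z_p\subset S^1$ in $(B,X)$ with $(B_\nu,X_{t,\nu})$. By Borel
localization, \cite[Thm.\ VII.1.5]{Br}, restriction to the fixed point
set is an isomorphism on $\HH^i_{\Z_p}$ for all large $i$. Hence
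\[
\dim\HH^i_{\Z_p}(B,X;\F_p)=\dim V_{t,\nu}\quad\text{for large }i.
\]
On the other hand, the Borel construction for $\Z_p$ is a circle bundle
over that for $S^1$, with Euler class $pu=0$. Therefore,
\[
\dim\HH^i_{\Z_p}(B,X;\F_p)=\dim E^i+\dim E^{i-1},
\]
and the right-hand side equals $\rk E$ for large $i$. Thus
$\rk E=\dim V_{t,\nu}$, and both assertions follow from
\eqref{eq:gysin}.
\end{proof}

\section{Proofs of Theorems \ref{thm:space} and \ref{thm:fixed}}
\label{sec:AB}

In this section we assume Theorem \ref{thm:char}.

\subsection{Invariant closed characteristics}

The following computation is standard in the theory of induced
characters.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $G=\langle c\rangle\rtimes P$, where $P$ is an $\ell$-group, and
suppose that every stabilizer $G_j$ is a proper subgroup. Let $\chi$ be
the character of a rational representation of $G_j$. Every conjugate of
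$c$ generates the normal subgroup $\langle c\rangle$.

If $c\notin G_j$, then $G_j$ contains no conjugate of $c$, and
$(\Ind_{G_j}^G\chi)(c)=0$. If $c\in G_j$, then $G_j$ contains all
conjugates of $c$. The character $\chi$ takes the same integer value on
them, since it is rational. Hence
\[
\big(\Ind_{G_j}^G\chi\big)(c)=[G:G_j]\,\chi(c),
\]
and $[G:G_j]$ is a positive power of $\ell$.

In both cases the value at $c$ is divisible by $\ell$. So the same is
true for every element of $\CI$, and the trivial character cannot lie in
$\CI$. This contradicts Theorem \ref{thm:char}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Suppose that there are finitely many closed characteristics. We apply
Theorem \ref{thm:fixed} with $\gamma=\id$. Note that a symmetry $g$
preserving a closed characteristic acts on it, in the Reeb time
parameter, by a rotation if $\eps(g)=1$ and by a reflection if
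$\eps(g)=-1$.

In case (i), the closure of the group generated by $g$ is a compact
abelian Lie group of symmetries. Elements of finite order are dense in
it and the conditions on $g$ are open, so we may assume that $g$ has
finite order. Then $g$ preserves a closed characteristic and acts on it
by a reflection. Thus $g^2$ fixes it pointwise, which is impossible.

In case (ii), the group $G$ acts on some closed characteristic by
rotations. Hence the commutator subgroup $[G,G]$ has a non-zero fixed
subspace. On this subspace $G$ acts through an abelian group, so there
is an invariant complex line. This is again a contradiction.
\end{proof}

\subsection{Space forms}

\begin{proof}[Proof of Theorem \ref{thm:space}]
A cyclic subgroup of $\mathrm U(n)$ is diagonalizable. It thus preserves
an irrational ellipsoid, whose Reeb flow descends to a pseudo-rotation
of $Y$. The converse follows from (i) with $\gamma=\id$, so it remains
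to prove (i) and (ii).

Changing the sign of the contact form reverses the flow and replaces
$\gamma$ by $\gamma^{-1}$. So we may assume that the form lifts to
$h\lambda$, where $\lambda$ is the standard form on $S^{2n-1}$ and $h>0$
is $\Gamma$-invariant. The lifted flow is then the Reeb flow on the
$\Gamma$-invariant star-shaped hypersurface
$\Sigma=\{\sqrt{h(z)}\,z\mid z\in S^{2n-1}\}$. A $\gamma$-invariant
closed characteristic projects to a prime orbit with an iterate in the
class of $\gamma$, and the projection is finite-to-one.

Let $G$ be a minimal non-cyclic subgroup of the centralizer of $\gamma$.
Then $G$ is quasi-elementary. This is clear if its order is a prime
power. Otherwise, let $\ell$ be the smallest prime dividing $|G|$. A
Sylow $\ell$-subgroup $P$ is proper, hence cyclic. By Burnside's
transfer theorem it has a normal complement, which is also proper, hence
cyclic.

If (i) failed, then $G$ would preserve a closed characteristic by
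Theorem \ref{thm:fixed}. It would act on this circle freely and by
rotations, and so it would be cyclic. This proves (i).

For (ii), let $G=\langle c\rangle\rtimes P$ be a minimal non-cyclic
subgroup of $\Gamma$. It suffices to find $\gamma\neq\id$ in the center
of $G$ and apply (i). Such an element exists if $G=P$. Otherwise, pick
subgroups $C_0\subset\langle c\rangle$ and $P_0\subset P$ of prime
order, and recall that all proper subgroups of $G$ are cyclic. If
$P_0\neq P$, then $\langle c\rangle P_0$ is cyclic, so $P_0$ is central.
If $C_0\neq\langle c\rangle$, then $C_0P$ is cyclic, so $C_0$ is
central. In the remaining case $|G|$ is a product of two primes. But a
group of such order acting linearly and freely on a sphere is cyclic,
\cite[Thm.\ 5.3.1]{Wo}. So this case does not occur.
\end{proof}

\section{Proof of Theorem \ref{thm:char}}
\label{sec:char}

The theorem follows by comparing the Euler characteristic of the
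filtered homology at small $t$ with its value at one well-chosen large
$t$. The choice is provided by the next result, which is proved in
Sections \ref{sec:window} and \ref{sec:degree}.

\begin{Proposition}
\label{prop:key}
There exist a prime $p>|G|$ with $p\equiv1\pmod m$, a number
$t\notin\CS$ and $\nu\geq\Lambda t$ such that $[V^i_{t,\nu}]\in\CI$ for
every degree $i$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Fix $p$, $t$ and $\nu$ as in the proposition. For
$s\in(0,t]\setminus\CS$, set
\[
\chi_s=\sum_i(-1)^i\big[\HH^i(B_\nu,X_s;\Q)\big].
\]
By Proposition \ref{prop:local} (i) and the exact sequence of a triple,
$\chi_s$ is independent of $s$ modulo $\CI$. By Lemma \ref{lem:small},
for small $s$ we have $\chi_s=\pm\eta$, where $\eta\colon G\to\{\pm1\}$
is a homomorphism.

For a finite abelian group $T$ with a $G$-action, $T/pT$ and the kernel
of multiplication by $p$ have the same character. So, by the universal
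coefficient theorem, $\chi_t=\sum_i(-1)^i[V^i_{t,\nu}]$, which lies in
$\CI$. We conclude that $\eta\in\CI$, and hence $1=\eta^2\in\CI$.
\end{proof}

\subsection{Long intervals of maximal dimension}
\label{sec:window}

Call a pair $(t,\nu)$ \emph{admissible} if
\[
t\notin\CS,\qquad t>2C+2,\qquad\Lambda t<\nu<2\Lambda t .
\]
The first step is the analogue of \cite[Thm.\ C]{CGG2}. It is essential
here that the bound is independent of the field.

\begin{Lemma}
\label{lem:bounded}
There is an integer $D$ such that
$\dim\HH^*(B_\nu,X_{t,\nu};\F)\leq D$ for all admissible pairs $(t,\nu)$
and all fields $\F$.
\end{Lemma}

\begin{proof}
Pick $s\in(t-C-1,t-C)$ outside $\CS$. Then $s>1$ and $s>t/2$. By
Proposition \ref{prop:bars} and the exact sequence of the triple
$(B_\nu,X_t,X_s)$,
\[
\dim\HH^*(B_\nu,X_t;\F)\leq\dim\HH^*(X_t,X_s;\F).
\]
The interval $[s,t]$ contains at most $r(1+(C+1)/a)$ points
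$\tau\in\CS$, and $\Lambda\tau\leq\nu\leq4\Lambda\tau$ for each of them.
By Proposition \ref{prop:local} (ii), each contributes at most $b$ to
the right-hand side.
\end{proof}

Set $L=(D+1)C+1$. By Dirichlet's theorem, we can fix a prime $p$ such
that
\begin{equation}
\label{eq:p}
p\equiv1\pmod m,\qquad p\geq p_0,\qquad pa>(r+1)L .
\end{equation}

\begin{Lemma}
\label{lem:window}
There exist $\nu$ and an open interval $W$ of length $L$, disjoint from
$\bigcup_jpa_j\Z$, such that for every $t\in W\setminus\CS$ the pair
$(t,\nu)$ is admissible and $E_{t,\nu}$ is a free $\F_p[u]$-module.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:bounded}, the function $\dim V_{t,\nu}$ attains its
maximum $D_p$ over all admissible pairs at some $(t_*,\nu_*)$. There is
an open interval $J\ni t_*$ such that $(t,\nu_*)$ is admissible for all
$t\in J$. Since $J$ avoids $\CS$, we have $\dim V_{t,\nu_*}=D_p$ on $J$.

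Let $k\geq1$ and $t\in p^kJ\setminus\CS$. Then $(t,p^k\nu_*)$ is
admissible, and $t/p\in p^{k-1}J\setminus\CS$ because $p\,\CS\subset\CS$.
By Proposition \ref{prop:smith} and induction on $k$,
\[
D_p\geq\dim V_{t,\,p^k\nu_*}\geq\dim V_{t/p,\,p^{k-1}\nu_*}=D_p .
\]
Thus the Smith inequality is an equality, and $E_{t,\,p^k\nu_*}$ is
free.

Choose $k$ so large that $p^kJ$ contains an interval of length $(r+1)L$,
and set $\nu=p^k\nu_*$. By \eqref{eq:p}, this interval contains at most
one point of each of the $r$ sets $pa_j\Z$. Divide it into $r+1$ open
intervals of length $L$. One of them contains none of these points.
\end{proof}

\subsection{Characters of the filtered homology}
\label{sec:degree}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $\nu$ and $W$ as in Lemma \ref{lem:window}, and write $E_t$ and
$V_t$ for $t\in W\setminus\CS$. Recall that $V_t=E_t/uE_t$.

\smallskip\noindent
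\emph{Step 1: modulo $\CI$, the character $[V_t^i]$ is independent of
$t$.} It suffices to cross one point $\tau\in W\cap\CS$. We have
$\Lambda\tau\leq\nu\leq4\Lambda\tau$ and
$\tau\notin\bigcup_jpa_j\Z$. So Proposition \ref{prop:local} (iii)
applies to
\[
N=\HH^*_{S^1}(X_{\tau+\delta},X_{\tau-\delta};\F_p).
\]
In particular, $N$ is finite-dimensional and hence a torsion
$\F_p[u]$-module. Since $E_{\tau+\delta}$ is free, the connecting map
$N\to E_{\tau+\delta}$ vanishes. The exact sequence of the triple thus
reduces to
\begin{equation}
\label{eq:short}
0\to E_{\tau+\delta}\to E_{\tau-\delta}\to N\to0 .
\end{equation}
As $[N^i]\in\CI$ for all $i$, the characters $[E_t^i]$ do not change
modulo $\CI$. Neither do the characters
\[
[V_t^i]=[E_t^i]-\eps\,[E_t^{i-2}].
\]

\smallskip\noindent
\emph{Step 2: for every $i$, there is a point $t\in W\setminus\CS$ with
$V_t^i=0$.} By \eqref{eq:short}, for $s<t$ the restriction map
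$E_t\to E_s$ is injective. Since $W$ has length $L$, we can pick points
$t_0<t_1<\dotsb<t_{D+1}$ in $W\setminus\CS$ with $t_{l+1}\geq t_l+C$. By
Proposition \ref{prop:bars}, the maps $V_{t_{l+1}}\to V_{t_l}$ are zero.
In other words, $E_{t_{l+1}}$ embeds into $uE_{t_l}$.

Fix $i$ and set
\[
n_l=\sum_{j\leq i}\dim V^j_{t_l}=\dim E^i_{t_l}+\dim E^{i-1}_{t_l},
\]
where the second equality holds because $E_{t_l}$ is free. Then
\[
n_{l+1}\leq\dim E^{i-2}_{t_l}+\dim E^{i-3}_{t_l}
\leq n_l-\dim V^i_{t_l}.
\]
By Lemma \ref{lem:bounded}, $n_0\leq D$, while $n_{D+1}\geq0$. Hence
$V^i_{t_l}=0$ for at least one $l\in\{0,\dotsc,D\}$.

\smallskip
Combining the two steps, we see that $[V_t^i]\in\CI$ for all $i$ and all
$t\in W\setminus\CS$. This proves the proposition, and with it Theorem
\ref{thm:char}.
\end{proof}

\end{document}
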